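# Overtwisted contact structures in families: the exact range of the h-principle on $S^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eliashberg's h-principle for overtwisted contact structures is parametric when an overtwisted disc is held fixed. We determine how far it holds on $S^3$ without this hypothesis. For Hopf invariant $k\ge0$ it holds in all degrees. For Hopf invariant $-n<0$ it holds in degrees below $n$ and fails in degree $n$, with infinite kernel. Such failures occur in every positive degree on every 3-manifold that carries a weakly fillable contact structure. We also show that the contact mapping class group of the sphere with Hopf invariant $-1$ is infinite dihedral, and that this sphere contains infinitely many non-loose unknots with the same classical invariants. These last two results correct the published classifications.

## 1. Introduction

Contact structures are positive and cooriented, and contactomorphisms preserve the coorientation. Let $\mathcal C(M)\subset\mathcal F(M)$ be the spaces of contact structures and of cooriented plane fields on an oriented 3-manifold $M$. A homotopy class in $\mathcal C(M)$ is *formally trivial* if it vanishes in $\mathcal F(M)$.

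Let $\xi_k$ be the overtwisted structure on $S^3$ with Hopf invariant $H=k$. As in [Vo], $H$ vanishes on the tight structure and is additive under connected sum, and $\xi_{-1}$ is supported by the negative Hopf band.

Eliashberg [E1] proved that $\mathcal C(M)\to\mathcal F(M)$ is a weak equivalence relative to a fixed overtwisted disc. The homotopy type without a fixed disc has been an open problem since then. Problem 31 of [EN] asks the corresponding question for contactomorphism groups.

### Previous results

- Dymara [Dy] constructed a surjection $\pi_0\mathrm{Cont}(S^3,\xi_k)\to\mathbb Z/2$. Taylor [Tay] showed that the map from overtwisted structures to plane fields has a homotopy section.
- Vogel [Vo] proved that the h-principle fails on $\pi_1$ for $\xi_{-1}$. His paper states that $\pi_0\mathrm{Cont}(S^3,\xi_k)$ is $\mathbb Z/2$ for $k\ne-1$ and $\mathbb Z/2\oplus\mathbb Z/2$ for $k=-1$, a result attributed to Chekanov. It also states that there are exactly two non-loose unknots with each possible pair of classical invariants.
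- Fernández [Fe] proved the full h-principle when the Euler class violates the Bennequin–Eliashberg bound. This never happens on a rational homology sphere.
- Fernández and Muñoz-Echániz [FM] found exotic loops of Lutz tubes and of standard spheres in some overtwisted manifolds. Whether a closed manifold other than $S^3$ can have a disconnected space of overtwisted discs is asked in [FFPS, Remark 1.4].

To my knowledge, the full h-principle was not known for any overtwisted sphere, and no failure on $\pi_j\mathcal C(M)$ with $j\ge2$ was known for an overtwisted structure.

### New results

**Theorem A.** *Consider the maps $\pi_j(\mathcal C(S^3),\xi_k)\to\pi_j(\mathcal F(S^3),\xi_k)$ for $j\ge1$.*

1. *If $k\ge0$, they are all isomorphisms.*
2. *If $k=-n<0$, they are isomorphisms for $j<n$. For $j=n$ the kernel contains an element of infinite order.*

So for $k\ge0$ the component of $\xi_k$ is weakly equivalent to a component of $\mathrm{Map}(S^3,S^2)$. By [Ha], $\mathrm{Cont}(S^3,\xi_k)$ is then the homotopy fibre of the orbit map from $SO(4)$ to that component.

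**Theorem B.** *Let $(M,\tau)$ be closed, connected and weakly symplectically fillable. Let $n\ge1$ and $\xi=\tau\#\xi_{-n}$. Then $\pi_n(\mathcal C(M),\xi)$ contains a formally trivial class whose image in $\pi_{n-1}\mathrm{Cont}(M,\xi)$ has infinite order. If $n=1$, then $(M,\xi)$ has infinitely many contact isotopy classes of overtwisted discs.*

**Theorem C.** *The group $\pi_0\mathrm{Cont}(S^3,\xi_{-1})$ is the infinite dihedral group $\mathbb Z/2*\mathbb Z/2$. For each $t\ge1$ and $r=\pm(t-1)$, it acts simply transitively on the Legendrian isotopy classes of oriented non-loose unknots with $(\mathrm{tb},\mathrm{rot})=(t,r)$. Every transverse knot in $\xi_{-1}$ that violates the Bennequin inequality is contactomorphic to infinitely many pairwise non-isotopic transverse knots.*

We do not compute the kernel in Theorem A(2) for $n\ge2$, nor the groups in degrees above $n$.

**The discrepancy with [Vo].** Theorem C contradicts the two statements about $\xi_{-1}$ quoted above. Those statements are in fact incompatible with each other. A contactomorphism preserving an oriented non-loose unknot with $\mathrm{tb}=1$ can be isotoped to have support in the complement. That complement is a standard Legendrian solid torus, whose contact mapping class group rel boundary is trivial. So the number of such knots must equal the order of the group.

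In [Vo, §3.3], a contactomorphism is made formally trivial by composing it, if necessary, with one that reverses the knot. As far as I can see, the argument needs the same binary choice a second time, to match the orders in which two retrograde connections are resolved. Our proofs do not use the classification results of [Vo]. They confirm its result for $k\neq-1$ and its discovery of non-isotopic overtwisted discs.

**Method.** The failure of the h-principle is measured by a complex of disjoint overtwisted discs (§2). Legendrian surgery maps any finite subcomplex to Konno's adjunction complex of a closed 4-manifold, where Seiberg–Witten theory detects an explicit sphere (§3). The positive results use sweep-outs by spheres, following Giroux and Vogel. The new ingredient there is an inequality between the Hopf invariant and the number of retrograde connections (§4).

### Standard results used

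**(T1)** [E1] On a compact connected $M$, contact structures include into plane fields by a weak equivalence, if both are prescribed near $\partial M$ and near a nonempty finite union of disjoint overtwisted discs.

**(T2)** [E2, EM] A tight structure on a ball is determined up to isotopy by its boundary foliation. The contactomorphism group of the tight $S^3$ is connected. In a tight manifold, a transverse knot bounding $\Sigma$ satisfies the Bennequin inequality $\mathrm{sl}\le-\chi(\Sigma)$.

**(T3)** [Co] A contact manifold containing a convex sphere with tight complement is tight.

**(T4)** [G1, G2] Let $\beta$ be the restriction of a contact form to an oriented sphere $S$. Then $S$ is convex if and only if some function $u$ satisfies
$$u\,d\beta+\beta\wedge du>0. \tag{$*$}$$
In that case the structure near $S$ is $\ker(\beta+u\,dt)$, and the characteristic foliation crosses $\{u=0\}$ into the *negative region* $\{u\le0\}$. Convex spheres are dense. A convex sphere has a tight neighbourhood if and only if its negative region is a disc. A sphere with finitely many singular points is convex if and only if its closed leaves are hyperbolic and it has no *retrograde connection*, meaning a leaf from a negative singular point to a positive one.

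## 2. The complex of overtwisted discs

In this section $M$ is compact and connected, and all plane fields equal a fixed contact structure near $\partial M$.

An *overtwisted disc* is a germ along $\{z=0,\ r\le\pi\}$ of a contact embedding of $(\mathbb R^3,\cos r\,dz+r\sin r\,d\theta)$. Translation in $z$ gives disjoint parallel copies. Let $K(\xi)$ be the simplicial complex whose vertices are the overtwisted discs of $\xi$ and whose simplices are the finite sets of pairwise disjoint discs.

Let $\zeta_p$ be a family of plane fields over a compact polyhedron $P$. A *marking* consists of a finite open cover $\{U_a\}$ of $P$ and continuous families $\Delta_a(p)$, $p\in U_a$, of overtwisted discs of $\zeta_p$, with $\Delta_a(p)\cap\Delta_b(p)=\emptyset$ for $a\ne b$. In particular $\zeta_p$ is contact near these discs. Indices come from a fixed large set.

Let $\mathcal E$ be the Kan complex whose simplices are marked families of contact structures, and identify spaces with their singular complexes. Adding discs, deleting discs or shrinking the $U_a$ changes a marking by a homotopy, provided the result is a marking. This is a variant of the resolution in [Tay].

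**Proposition 2.1.** *The map $\mathcal E\to\mathcal F(M)$ is a weak equivalence. The map $\mathcal E\to\mathcal C(M)$ is a fibration, and its fibre over $\xi$ is weakly equivalent to $K(\xi)$.*

*Proof.* Let $\zeta_p$, $p\in D^j$, be plane fields that are contact and marked over a collar of $\partial D^j$. Cover the rest of $D^j$ by finitely many small balls $U_b$. Choose pairwise disjoint small balls $B_b\subset M$ such that $B_b$ misses the existing discs for $p$ near $\overline U_b$. By a homotopy of plane fields supported in $B_b$ and near $\overline U_b$, create a fixed overtwisted disc in $B_b$ over $U_b$. The whole family is now marked.

Triangulate $D^j$ finely and make the family contact by induction on skeleta. Over a simplex $\sigma$, keep it fixed near those $\Delta_a$ with $\sigma\subset U_a$. An isotopy makes these discs independent of $p\in\sigma$, so (T1) applies. The discs kept fixed over a simplex were also kept fixed over its faces, so the induction continues. The result is marked after slightly shrinking the cover. This proves the first claim.

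Gray's theorem transports markings, so $\mathcal E\to\mathcal C(M)$ is a fibration. Its fibre consists of markings of the constant family $\xi$. Up to homotopy, a marking by *constant* discs is the same as a map to $K(\xi)$, via partitions of unity and open stars.

Take any marking over $D^j$. After shrinking the cover, choose $j+1$ thin slabs parallel to each $\Delta_a(p)$, disjoint from each other and from all the discs. Choose a fine refinement of the cover, coloured with $j+1$ colours so that sets of equal colour are disjoint. For a set $U'\subset U_a$ of colour $l$, some fixed overtwisted disc lies in the $l$-th slab of $\Delta_a(p)$ for all $p\in U'$. These discs form a constant marking disjoint from the given one. Hence every marking is homotopic to a constant one, relative to any boundary collar where it is already constant. ∎

The long exact sequence gives the following.

**Corollary 2.2.** *Let $\xi$ be overtwisted. Then $\pi_j(\mathcal C,\xi)\to\pi_j(\mathcal F,\xi)$ is split surjective. Write $E_j$ for its kernel.*

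1. *For $j\ge2$, the boundary map $E_j\to\pi_{j-1}K(\xi)$ is an isomorphism.*
2. *$E_1$ acts simply transitively on $\pi_0K(\xi)$. The stabiliser in $\pi_1\mathcal C$ of any component is isomorphic to $\pi_1\mathcal F$.*
3. *A formally trivial sphere of contact structures that admits a marking is null-homotopic in $\mathcal C$.*

By Gray's theorem, the boundary map and the action factor through $\pi_{j-1}\mathrm{Cont}(M,\xi)$.

## 3. Essential spheres of overtwisted discs

### 3.1 The cycle

Write $(S^3,\xi_{-1})$ as the open book with page $D^*S^1$ and monodromy a negative Dehn twist. The map $(q,p)\mapsto(-q,-p)$ of the page induces a contact involution $\psi$. Let $O,O'$ be the zero sections of two pages. They form a Legendrian Hopf link, and each has $\mathrm{tb}=1$. Each is reversed by $\psi$, so each has $\mathrm{rot}=0$.

Legendrian surgery on $O\cup O'$ changes the monodromy to a positive twist, and so yields the tight sphere $Y$. Attaching the corresponding $0$-framed handles to $B^4$ gives
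$$X_0=(S^2\times S^2)\setminus\mathring B^4,\qquad \partial X_0=Y.$$
Near $O$ and $O'$, the map $\psi$ is the standard reflection of $J^1S^1$, which extends over arbitrarily thin Weinstein handles. Thus $\psi$ extends to a diffeomorphism of $X_0$ that acts by $-1$ on $H_2$ and is a contactomorphism of $Y$.

Fix any overtwisted disc $\Delta^+$ of $\xi_{-1}$ and put $\Delta^-=\psi\Delta^+$. Fix a Darboux ball $B$ disjoint from $\Delta^\pm,O,O'$, and use it to form
$$\xi=\tau\#\xi_{-1}\#\cdots\#\xi_{-1}\cong\tau\#\xi_{-n}.$$
A subscript $i$ refers to the $i$-th summand. Discs in different summands are disjoint, so $K(\xi)$ contains the $(n-1)$-sphere
$$z_n=\{\Delta_1^+,\Delta_1^-\}*\cdots*\{\Delta_n^+,\Delta_n^-\}.$$

**Theorem 3.1.** *If $\tau$ is weakly fillable, then $z_n$ has infinite order in $\widetilde H_{n-1}(K(\xi);\mathbb Z)$.*

It suffices to fix a finite subcomplex $K_0\supset z_n$ and construct a homomorphism $\widetilde H_{n-1}(K_0)\to\mathbb Z$ that is odd on $z_n$.

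### 3.2 Moving one handle to another

For a Legendrian link $L\subset Y$, let $W$ be $Y\times[0,1]$ with Weinstein handles attached along $L\times1$. Extend the core of each handle vertically down to $Y\times0$.

**Lemma 3.2.** *Let $\phi$ be a contactomorphism of $Y$, and let $\Lambda$ be a Legendrian knot disjoint from $\phi\Lambda$. There are a Legendrian link $L\supset\Lambda\cup\phi\Lambda$ and a diffeomorphism $F$ of $W$ such that:*

- *$F=\phi\times\mathrm{id}$ near $Y\times0$, and $F=\mathrm{id}$ near the upper boundary;*
- *$F$ maps the core belonging to $\Lambda$ to the core belonging to $\phi\Lambda$;*
- *$F$ is isotopic, rel the upper boundary, to a product of Dehn twists in $(-2)$-spheres on which $c_1$ vanishes.*

*Proof.* By (T2) there is a contact isotopy $\phi_s$ from the identity to $\phi$. Composing with a fast loop of Hopf rotations makes it positive. Put $\Lambda^j=\phi_{j/r}\Lambda$ with $r$ large. In a standard neighbourhood of $\Lambda^j$, the knot $\Lambda^{j+1}$ is the 1-jet of a positive function. So it is a contact-framed parallel copy with the same rotation number. Perturb $\Lambda^1,\dots,\Lambda^{r-1}$ to make all these knots disjoint, and let $L=\bigcup_j\Lambda^j$.

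For each $j$ choose a thickened annulus $A\times[-2,2]\subset Y$ in which $\Lambda^j$ and $\Lambda^{j+1}$ are the cores of $A\times\{-1\}$ and $A\times\{1\}$, with contact framing given by $A$. The union of $A\times[-2,2]\times[0,1]$ with their two handles is a Lefschetz fibration over a rectangle, with two critical points. The two cores are thimbles over disjoint arcs ending on the bottom edge.

A half twist exchanging the critical values, followed by a slide along the bottom edge, takes the first arc to the second. It is the identity near the other three edges. Lift it, cut it off near $\partial A$, and extend it by the identity to a diffeomorphism $F_j$ of $W$. Then $F_j$ takes the $j$-th core to the next one. On $Y\times0$ it slides $\Lambda^j$ to $\Lambda^{j+1}$. It is isotopic to a Dehn twist in the matching sphere, on which $c_1$ is the difference of the two rotation numbers, namely zero.

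The product $F_{r-1}\cdots F_0$ has all the required properties, except that its restriction $\chi$ to $Y\times0$ need not be $\phi$. The isotopies from the identity to $\chi$ and to $\phi$ move $\Lambda$ along homotopic paths of smooth knots. By isotopy extension, $\chi$ is isotopic to $\phi$ through diffeomorphisms taking $\Lambda$ to $\phi\Lambda$. Insert this isotopy in a collar. ∎

### 3.3 A closed 4-manifold

**Proposition 3.3.** *There is a closed symplectic $N'$ with $b^+(N')>n+1$ for which the following holds. Put $N=N'\#\,n(S^2\times S^2)$, and let $\mathfrak s$ be the sum of the canonical spin$^c$ structure of $N'$ and the spin structure.*

1. *For each vertex $v$ of $K_0$ there is an embedded sphere $\Sigma_v\subset N$ with $\Sigma_v^2=0$ and $c_1(\mathfrak s)\cdot\Sigma_v=\pm2$. Adjacent vertices have disjoint spheres.*
2. *Let $\Sigma_i^\pm$ be the spheres of $\Delta_i^\pm$. There are disjoint domains $Q_i\supset\Sigma_i^\pm$ and diffeomorphisms $f_i$ supported in $\mathring Q_i$, with $f_i\Sigma_i^+=\Sigma_i^-$ and $f_i^*\mathfrak s=\mathfrak s$.*
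3. *The bundle over $T^n$ with monodromies $f_1,\dots,f_n$ is a fibrewise connected sum of bundles with fibres $N'$ and $\#^n(S^2\times S^2)$. In the latter, $f_i$ acts by $-1$ on $H_2$ of the $i$-th summand and trivially on the others.*

*Proof.* Choose neighbourhoods of the vertex discs of $K_0$, disjoint for adjacent vertices. In the neighbourhood of $v$ choose a disc $D_v$ whose boundary $\Lambda_v$ is Legendrian with $\mathrm{tb}=1$ and $\mathrm{rot}=2$. The connected sum of the boundaries of two parallel overtwisted discs will do. Choose $D_i^+$ inside the $i$-th summand and put $D_i^-=\psi D_i^+$. After a small perturbation, all the knots $\Lambda_v,O_i,O_i'$ are disjoint.

Let $X$ be a weak filling of $\tau$, and regard $(M,\xi)$ as the boundary of the smooth manifold $X\natural\, nB^4\cong X$. Attach thin handles along the $O_i$ and $O_i'$. This gives $X\natural\, nX_0$, with contact boundary $(M,\tau)\#Y_1\#\cdots\#Y_n$.

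In each $Y_i$ apply Lemma 3.2 to $\psi$ and $\Lambda_i^+$, obtaining a link $L_i$. After a Legendrian isotopy fixing $\Lambda_i^\pm$, it misses the ball $B$ and all other $\Lambda_v$. Attach Weinstein handles along all $L_i$ and all remaining $\Lambda_v$, and call the result $X_1$.

Replacing each $X_0$ by a standard symplectic ball shows that $X_1=X_1'\#\,n(S^2\times S^2)$, where $X_1'$ is obtained from the weak filling $X$ by attaching Weinstein handles. So $X_1'$ is a weak filling, and it embeds in a closed symplectic $N'$ [E3, Et]. We make $b^+(N')$ large by first taking a boundary sum with a Stein domain of large $b^+$. Then $X_1\subset N$.

(1) Let $\Sigma_v$ be the union of $D_v$, pushed slightly inwards, and the core of the handle on $\Lambda_v$. Its square is $\mathrm{tb}-1=0$, and the disjointness is clear.

The cobordism $U=X_1\setminus\mathring X$ is a trace of Legendrian surgeries on $(M,\xi)$. It therefore has an almost complex structure $J$ with $c_1(J)\cdot\Sigma_v=\pm\mathrm{rot}(\Lambda_v)$. The group $H_2(U)$ is generated by the homology of the trace of the second round of surgeries and by the classes of the handles on $O_i,O_i'$. On the former, $c_1(\mathfrak s)=c_1(J)$ by construction. On the latter, both vanish. This proves (1).

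(2) Let $Q_i=X_0\cup W$ be the $i$-th copy of $X_0$ with the handles along $L_i$. Let $f_i$ be $\psi$ on $X_0$ and $F$ on $W$. It takes $\Sigma_i^+$ to $\Sigma_i^-$.

Up to isotopy, $f_i$ is a product of the Dehn twists of Lemma 3.2 and a diffeomorphism supported in a copy of $X_0$. Each factor is supported in a simply connected domain with nondegenerate intersection form on which $c_1(\mathfrak s)=0$. Hence each factor preserves $\mathfrak s$.

(3) Since $W$ is simply connected, we can isotope $f_i$ inside $Q_i$ so that it also preserves a tube from $X_0$ to $\partial Q_i$. It then preserves the 3-ball separating $X_0$ and the tube from the rest of $Q_i$. By Cerf's theorem [Ce] we can make it the identity near this ball. These isotopies have disjoint supports, so they do not change the bundle, and (3) follows. ∎

### 3.4 Proof of Theorem 3.1

We use two theorems. Taubes [Tau] proved that the canonical spin$^c$ structure of $N'$ has formal dimension $0$ and Seiberg–Witten invariant $\pm1$. The second is this case of [BK, Theorem 1.1].

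> Let a family over a closed $n$-manifold $T$ be a fibrewise connected sum of families with fibres $(N',\mathfrak s')$ and $(N'',\mathfrak s'')$, with both spin$^c$ structures preserved by the monodromy. Suppose that $\mathfrak s'$ has formal dimension $0$, that $b^+(N')>n+1$, and that $b_1(N'')=0$, $b^+(N'')=n$ and $c_1(\mathfrak s'')^2=\sigma(N'')$. Then the mod 2 families invariant is $SW(N',\mathfrak s')\,\langle w_n(H^+(N'')),[T]\rangle$.

For the bundle of Proposition 3.3, $H^+(N'')$ is the sum of the $n$ Möbius bundles pulled back from the factors of $T^n$. So **its mod 2 families invariant is $1$.**

Let $\Pi$ be the contractible space of metrics and self-dual perturbations on $N$. Let $\Pi^\circ$ be the open subset where the Seiberg–Witten equations for $\mathfrak s$ have no solution. The formal dimension is $-n$ and $b^+(N)>n+1$. After choosing a homology orientation, the signed count of solutions over generic $n$-chains defines
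$$\mathrm{sw}:\widetilde H_{n-1}(\Pi^\circ)\cong H_n(\Pi,\Pi^\circ)\to\mathbb Z.$$

We map $K_0$ to $\Pi^\circ$ by neck stretching, following Kronheimer–Mrowka [KM] and Konno [Ko]. In a thin tubular neighbourhood of each $\Sigma_v$ fix a neck $T_v=S^2\times S^1\times[0,1]$, with last coordinate $s_v$. Take the necks disjoint for adjacent vertices, with $T_i^-=f_iT_i^+\subset Q_i$.

Let $g$ be a metric and $w=(w_v)$ a vector of nonnegative weights. Call $(g,w)$ *admissible* if the support of $w$ is a nonempty simplex of $K_0$ and $g$ is the standard product metric on $T_v$ whenever $w_v>0$. Fix a bump function $\rho$ on $(0,1)$ and put
$$g^\ell=g+\ell^2\sum_v w_v\,\rho(s_v)\,ds_v^2.$$

For a compact family of admissible pairs and large $\ell$, the unperturbed equations for $g^\ell$ have no solution. Indeed, if $\kappa$ is the scalar curvature, a solution satisfies
$$\int|F_A|^2=2\int|F_A^+|^2-4\pi^2c_1(\mathfrak s)^2\le C\int\min(\kappa,0)^2-4\pi^2c_1(\mathfrak s)^2 .$$
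The right side is independent of $\ell$, because $\kappa>0$ on the stretched necks. But $F_A$ has a fixed nonzero period on each $S^2$ in a neck. So the left side is at least $c\,\ell\max_v\sqrt{w_v}$ for some $c>0$.

At a point of $K_0$ with barycentric coordinates $(t_v)$, put $w_v=\max(0,t_v-\epsilon)$ for a small fixed $\epsilon>0$. The condition on $g$ is convex and can be met locally by a constant metric. A partition of unity therefore gives an admissible family $\lambda$ over $K_0$. Stretching it defines our homomorphism
$$\mathrm{sw}\circ\lambda_*:\widetilde H_{n-1}(K_0)\to\mathbb Z.$$
Any compact admissible family $(g,w)$ is homotopic to $\lambda\circ(w/\sum w_v)$ through admissible families: interpolate linearly, first in $w$ and then in $g$. So we may evaluate on $z_n$ using any admissible family lying over it.

On each $Q_i$ choose a path of metrics $g^i_t$, $t\in[0,1]$, that is fixed near $\partial Q_i$. Require it to be constant and standard on $T_i^+$ for $t\le1/3$, and equal to $f_{i*}g_0^i$ for $t\ge2/3$. Choose a weight $w^+(t)$ that is $1$ near $0$ and vanishes for $t\ge1/3$, and put $w^-(t)=w^+(1-t)$.

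Using the $i$-th coordinate on $Q_i$ gives a family $g^\ell$ over $[0,1]^n$. Its boundary is admissible and maps to $z_n$ with degree $\pm1$. Opposite faces are identified by the $f_i$. So the family is a fibrewise metric on the bundle of Proposition 3.3, with no solutions over the image of $\partial[0,1]^n$. Hence $\mathrm{sw}(\lambda_*z_n)$ reduces mod 2 to the families invariant, which is $1$. ∎

### 3.5 Proof of Theorem B

For $n\ge2$, Theorem 3.1 shows that $z_n$ has infinite order in $\pi_{n-1}K(\xi)$. Now apply Corollary 2.2(1).

Let $n=1$. Apply Corollary 2.2(2) to the ball $B'=(S^3\setminus\mathring B,\xi_{-1})$. It gives a formally trivial loop $\gamma$, with monodromy $g$ supported in $B'$, such that $g\Delta^+$ and $\Delta^-$ lie in one component of $K(B')$.

Suppose that for some $r>0$ an edge path in $K(\xi)$ joins $g^r\Delta^+$ to $\Delta^+$. Choose a Darboux ball outside $B'$ that misses the finitely many discs of this path, and add a second summand $\xi_{-1}$ there. In $H_1(K(\tau\#\xi_{-2}))$ we get
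$$\sum_{j=0}^{r-1}g^jz_2=(g^r\Delta_1^+-\Delta_1^+)*(\Delta_2^--\Delta_2^+)=0.$$
In the new manifold, $\gamma$ is marked by the fixed disc $\Delta_2^+$. It is therefore contractible by Corollary 2.2(3), and $g$ acts trivially on the homology of the complex. Thus $rz_2=0$, contradicting Theorem 3.1.

So the discs $g^r\Delta^+$ lie in distinct components of $K(\xi)$. They are pairwise non-isotopic by Proposition 2.1, and $g$ has infinite order. ∎

## 4. Spheres with tight complement

**Proposition 4.1.** *There is a universal sign $\varepsilon$ with the following property. Let $\xi$ be an overtwisted structure on $S^3$. Let $S$ be a sphere with tight complement, finitely many singular points and $m$ retrograde connections. Then*
$$1\le\varepsilon H(\xi)\le m-1.$$

We show in §5 that $\varepsilon=-1$. Degenerate singular points and arbitrary chains of connections are allowed. This is what lets us treat any number of parameters.

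*Proof.* **Step 1: $S$ has no closed leaf.** A closed leaf is a Legendrian unknot with $\mathrm{tb}=0$. Its two transverse push-offs are unknots on opposite sides of $S$, with $\mathrm{sl}=\pm\mathrm{rot}$. One of them violates the Bennequin inequality in a tight ball, which is impossible. By (T3) and (T4), it follows that $m\ge1$.

**Step 2: a cube of convex spheres.** Choose a point on each retrograde connection. Near the $i$-th point choose coordinates with $\xi=\ker(dy+t\,dx)$ and $S=\{t=0\}$, where $t>0$ always denotes the same side of $S$. After rescaling, the chart contains $B_i\times[-1,1]$, where
$$B_i=[-1,1]\times[a_i,b_i]\subset S$$
is a thin box around the point. Leaves cross $B_i$ from the *entrance* $x=-1$ to the *exit* $x=1$, and $(*)$ reads $u_x<0$.

Perturb $S$ generically near the $m$ points. Any retrograde connection or closed leaf of the new foliation must meet the perturbed region. So, by the Kupka–Smale argument, there is no retrograde connection and all closed leaves are hyperbolic. By (T4) we get a function $u$ satisfying $(*)$ on the perturbed sphere.

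Almost every leaf crosses $\{u=0\}$, since the flow expands an area form on one side and contracts one on the other. Choose the $a_i,b_i$ generically, and slide $\{u=0\}$ along the leaves until it crosses every horizontal side of every box. Now $u>0$ at the entrance corners and $u<0$ at the exit corners. Undo the perturbation, and keep $u$ only outside the boxes and near their boundaries.

Write $u_{\rm in}$ and $u_{\rm out}$ for the values of $u$ on the entrance and exit. After shrinking a box slightly, we may prescribe $u$ near its boundary freely, subject to $u_x<0$, provided we decrease $u_{\rm in}$ and increase $u_{\rm out}$. So we may assume that $u_{\rm in}$ has sign pattern $(+,-,+)$ and $u_{\rm out}$ has sign pattern $(-,+,-)$, with simple zeros.

Replace $B_i$ by a graph $t=f(x,y)$ supported in its interior, and let $h$ be the resulting holonomy from entrance to exit. In coordinates $(x,y_0)$, where $y_0$ is the entrance height of a leaf, we have $\beta=k\,dy_0$, and $(*)$ reads $(u/k)_x<0$. So $u$ extends over the graph if
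$$u_{\rm in}(y)>u_{\rm out}(h(y))/h'(y)\quad\text{for all }y. \tag{1}$$

Let $E\subset(a_i,b_i)$ be a compact interval whose interior contains all zeros of $u_{\rm in}$ and $u_{\rm out}$. Then (1) holds if $h(E)\cap E=\emptyset$ and both $h'$ and $(h^{-1})'$ are sufficiently small on $E$. The leaves satisfy $dy/dx=-f$ and the box is thin. So such an $h\le\mathrm{id}$ is realised by an *upper graph* $f\ge0$, and such an $h\ge\mathrm{id}$ by a *lower graph* $f\le0$.

For $I\subset[m]=\{1,\dots,m\}$, let $S_I$ use the upper graph over $B_i$ for $i\in I$ and the lower graph otherwise. All the $S_I$ are convex. They have the same singular points, and the same $\beta$ and $u$ outside the boxes.

Let $R_I$ be the negative region of $S_I$, and let $R$ be its part outside the boxes. Then $R$ meets $\partial B_i$ in three arcs: a *tail* on the entrance and two *heads* around the exit corners. Inside $B_i$, the region $R_I$ consists of a band from the tail to one head and a half-disc along the other head. The band goes to the head near $y=b_i$ if $i\notin I$, and to the head near $y=a_i$ if $i\in I$.

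**Step 3: reduction to minimal steps.** Call $I$ *tight* if $R_I$ is a disc. The sets $\emptyset$ and $[m]$ are tight, because their spheres are convex and bound balls with tight interior.

For tight $I\subset J$, take the region between $S_I$ and $S_J$, add invariant collars, and cap it off with two tight balls. Call the resulting structure on $S^3$ $\xi_{I,J}$. Then
$$\xi_{\emptyset,[m]}\cong\xi,\qquad \xi_{I,J'}\cong\xi_{I,J}\#\xi_{J,J'}\quad\text{for tight }I\subset J\subset J'.$$

Suppose $I\subsetneq J$ are tight with no tight set strictly between them, and let $d=|J\setminus I|$. We claim:
$$H(\xi_{I,J})=\varepsilon(d-1),\qquad\text{and }\xi_{I,J}\text{ is tight if }d=1. \tag{2}$$
Given (2), take a maximal chain of tight sets, with $l\ge1$ steps. Then $\varepsilon H(\xi)=m-l$. If $l=m$, then $\xi$ is a connected sum of tight spheres, contradicting (T3). So the proposition follows from (2).

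**Step 4: a minimal step is a wheel.** Number the boxes of $J\setminus I$ by $1,\dots,d$, and now let $R$ be the negative region outside these $d$ boxes. It is obtained by cutting the disc $R_I$ along $d$ bands, so it consists of $d+1$ discs. Regard these as vertices.

The bands of $R_I$ and $R_J$ give edges $e_i$ and $e_i'$ with a common tail vertex $t_i$. Both sets of edges are spanning trees. An intermediate set is tight exactly when the corresponding mixture of edges is a tree.

Write $\partial e_i'=\sum_j A_{ij}\,\partial e_j$. Then $\det A\ne0$, while every proper nonempty principal minor vanishes. Consider the directed graph with an arrow $i\to j$ whenever $A_{ij}\ne0$. It has a cycle, because $\det A\neq 0$. A shortest cycle has no chord, so its principal minor is nonzero. It therefore has length $d$, and there are no other arrows.

After renumbering modulo $d$, the edge $e_i'$ thus has the same endpoints as $e_{i+1}$. Both $t_i$ and $t_{i+1}$ are endpoints of $e_{i+1}$. So $t_1,\dots,t_d,t_1$ is a closed walk in a tree that uses each edge at most once, and it must be constant.

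Hence all tails lie on one disc $c$. The other discs $v_1,\dots,v_d$ carry the heads, with $e_i$ ending at $v_i$ and $e_i'$ ending at $v_{i+1}$. The boxes and the $v_i$ alternate around an annulus. One complementary disc, the *inner* one, consists of $c$ and $d$ positive discs $p_1,\dots,p_d$. The *outer* disc is positive.

The flow leaves $c$ along its $d$ tails and enters along the rest of its boundary. It never enters $p_i$. So the singular points have total index $1-d$ in $c$, and total index $1$ in each $p_i$.

**Step 5: the case $d=1$.** Here the flow enters $c$ along one arc and leaves along the tail. There is a nowhere zero form on $c$ that equals $\beta$ near $\partial c$ and satisfies $(*)$ with the same $u$. To build it, take a product foliation from the first arc to the second, and scale its form so that $u/k$ decreases along each leaf.

Interpolate linearly to this form in the model $\beta+u\,dt$. Both $S_I$ and $S_J$ stay convex, so $\xi_{I,J}$ does not change.

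Now interpolate between the lower and upper graphs. On each intermediate sphere, every leaf through the box comes from the positive disc $p_1$ and never returns to the box. So there is no retrograde connection and no new closed leaf, and all these spheres are convex. Tightness of the enclosed ball is preserved by an isotopy through convex spheres. Hence $\xi_{I,J}$ is tight, by (T3).

**Step 6: the Hopf invariant.** Let $D$ be a thin neighbourhood of the union of the inner disc and the boxes. For both $S_I$ and $S_J$, the positive part of $D$ consists of $d$ half-discs along $\partial D$, each containing one $p_i$. An isotopy of $D$ rel boundary that turns the inner disc through $1/d$ of a revolution takes $R_J$ to $R_I$. The direction of the turn is always the same, because passing to the upper graph always moves the band to the same side of the flow.

Consider the following loop of characteristic foliations.

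1. Pass from $S_I$ to $S_J$ by changing the graphs.
2. Apply the isotopy just described.
3. Return to the foliation of $S_I$ by linear interpolation, after rescaling so that the two functions $u$ agree.

The last two stages consist of convex spheres, so appending them does not change $\xi_{I,J}$. We obtain a plane field on $S\times[0,1]$ that agrees with the invariant tight one outside $D\times(0,1)$.

In the product trivialisation of $D\times[0,1]$, the positive and negative singular points are the preimages of the two poles under the Gauss map. Thus $H(\xi_{I,J})$ is, up to a universal sign, the linking number of the two cycles that they trace out, closed up as for a braid.

Gather the singular points in each of $c,p_1,\dots,p_d$ at one point, weighted by index. This does not change the linking number. In the first stage the points do not move. In the third stage they stay in fixed disjoint discs, so that stage can be straightened. What remains is the second stage: $d$ positive strands of weight $1$ make $1/d$ of a turn about one negative strand of weight $1-d$. The linking number is $\pm(d-1)$, with a universal sign. This proves (2). ∎

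## 5. Proof of Theorem A

Sweep out $S^3\subset\mathbb R^4$ by the levels $S_t=\{x_4=t\}$. A *slab* is the union of the levels over an open interval of $[-1,1]$. Put
$$Z(\xi)=\{t:\text{ every neighbourhood of }S_t\text{ is overtwisted}\}.$$

**Lemma 5.1.** *A slab is overtwisted if and only if its interval meets $Z(\xi)$. This is an open condition on $\xi$.*

*Proof.* Suppose the interval misses $Z(\xi)$. Any compact part of the slab is covered by finitely many tight slabs. Choose convex spheres in their overlaps and apply (T3). The converse is clear, and openness follows from Gray's theorem. ∎

Suppose that $\xi$ is overtwisted, that every level has finitely many singular points, and that $Z(\xi)=\{t_1,\dots,t_r\}$ is finite. Cut along convex spheres between these levels. This writes $\xi$ as a connected sum of $r\ge1$ overtwisted spheres, and $S_{t_a}$ has tight complement in the $a$-th one. If $S_{t_a}$ has $m_a$ retrograde connections, Proposition 4.1 gives
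$$1\le\varepsilon H(\xi)\le\sum_a(m_a-1). \tag{3}$$

**Lemma 5.2.** *A generic smooth family $\xi_p$ over a closed $j$-manifold has these properties.*

1. *Every level has finitely many singular points.*
2. *If $r$ distinct levels of one $\xi_p$ carry $m_1,\dots,m_r$ retrograde connections, then $\sum(m_a-1)\le j$.*
3. *Suppose $j=1$ and a level carries two retrograde connections. Then its singular points are nondegenerate, it has no other saddle connection, and the splitting functions of the two connections are local coordinates in the $(p,t)$-plane.*

*Proof.* The characteristic vector field has nonzero divergence at its zeros, so its linear part there has rank at least one. A non-isolated zero then requires vanishing to infinite order along a curve. Jet transversality excludes this, which gives (1).

Suppose a leaf converges to a positive zero. The eigenvalues there satisfy $\lambda_1>0\ge\lambda_2$. By the centre-stable manifold theorem with parameters, each nearby vector field has a $C^1$ curve containing every forward orbit that stays near this point, and the curve depends in a $C^1$ way on the field. This does not require the zero to be nondegenerate or to persist. The same holds in backward time at a negative zero.

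So the existence of a retrograde connection uniformly close to a given one forces one $C^1$ equation: the *splitting function*, which is the signed distance between the two curves on a transversal, must vanish. Perturbing the contact form near a point of the connection changes this function with nonzero derivative and leaves the other connections unchanged.

A configuration as in (2) therefore gives $\sum m_a$ independent equations in the $j+r$ unknowns $(p,t_1,\dots,t_r)$. If $\sum m_a>j+r$, Sard's theorem shows that a generic nearby family has no nearby configuration. The space of families together with a configuration is separable and metrisable, using the uniform topology on connections. Countably many such local conditions thus suffice, and Baire's theorem gives (2).

A degenerate zero or another saddle connection is one more independent condition. So the same argument, with Sard's theorem in equal dimensions for the last assertion, gives (3). ∎

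**Lemma 5.3.** *A family $\xi_p$, $p\in S^j$, for which every $Z(\xi_p)$ is infinite admits a marking.*

*Proof.* View $S^j$ as the boundary of a cube. There is a number $\nu$ such that, in every regular cubical subdivision, each top cell meets fewer than $\nu$ others. By Lemma 5.1 and compactness, there is $\delta>0$ such that every $Z(\xi_p)$ contains $\nu$ points at mutual distance greater than $\delta$.

For each $p$, take intervals of length $\delta/3$ centred at these points, and an overtwisted disc in each corresponding slab. By Gray's theorem these discs continue, in the same slabs, over a neighbourhood of $p$. Subdivide so finely that each cell lies in such a neighbourhood.

An interval of length $\delta/3$ meets at most one of the $\nu$ intervals available to a cell. So we can go through the top cells in turn, choosing for each an interval disjoint from those already chosen for its neighbours. The corresponding discs, over slightly enlarged cells, form a marking. ∎

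*Proof of Theorem A.* Take a generic $j$-sphere in the component of $\xi_k$. By (3) and Lemma 5.2, every $Z(\xi_p)$ is infinite unless $1\le\varepsilon k\le j$. By Lemma 5.3 and Corollary 2.2, the map $\pi_j\mathcal C\to\pi_j\mathcal F$ is therefore an isomorphism unless $1\le\varepsilon k\le j$.

Theorem B, applied to the tight sphere, shows that for $k=-n$ and $j=n$ the kernel has an element of infinite order. Hence $\varepsilon=-1$, and both parts of the theorem follow. ∎

## 6. Proof of Theorem C

Put $\xi=\xi_{-1}$, $G=\pi_0\mathrm{Cont}(S^3,\xi)$ and $\mathcal V=\pi_0K(\xi)$.

The group $\mathrm{Diff}^+(S^3)\simeq SO(4)$ is connected, and its fundamental group is generated by rotation in one plane [Ha]. This rotation preserves the torus-invariant model of $\xi$, obtained by a half Lutz twist along a Hopf fibre. So $G\cong\pi_1(\mathcal C,\xi)$.

Also $\pi_1\mathcal F(S^3)\cong\pi_4(S^2)=\mathbb Z/2$. By Corollary 2.2 and Theorem B, **$\mathcal V$ is infinite, and $G$ acts on it transitively with stabilisers of order two.** We will make $\mathcal V$ the vertex set of a line.

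### Edges

A convex sphere $\Sigma$ with overtwisted neighbourhood determines an element $x(\Sigma)\in\mathcal V$. Indeed, any two overtwisted discs in an open invariant neighbourhood are both disjoint from a third. This element is unchanged by isotopies through convex spheres.

Call a cooriented sphere $S$ *special* if it has tight complement, nondegenerate singular points, and exactly two saddle connections, both retrograde. Apply §4 to it. Neither $\{1\}$ nor $\{2\}$ is tight, since otherwise $\xi$ would be tight by (2). So the configuration is the wheel with $d=2$. Join $x(S_{\{1\}})$ and $x(S_{\{2\}})$ by an edge.

A special sphere has no closed leaf and no oriented cycle of connections. Its other separatrices therefore start or end at nodes. So both small perturbations and changes of holonomy in thin boxes give convex spheres, as long as both connections are broken.

Let $s_1,s_2$ be the splitting functions, taken positive on the upper graphs. It follows that a sphere near $S$ with $s_1>0>s_2$ is isotopic to $S_{\{1\}}$ through convex spheres. The same holds for $s_2>0>s_1$ and $S_{\{2\}}$. In particular the edge depends only on $S$.

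### $G$ is transitive on oriented edges

Take two special spheres, each with its connections numbered. By the freedom in Step 2 of §4, we may use for both the same boxes, the same $u$ near the boxes, and the same graphs.

By Step 4, a diffeomorphism between the spheres is the identity on the boxes and matches the negative regions. Rescale so that the functions $u$ agree, and interpolate linearly between the two forms $\beta$. All four spheres $S_I$ remain convex. Gray's theorem and (T2) now give a contactomorphism of $(S^3,\xi)$ taking the first oriented edge to the second.

### The graph is connected

Choose the representative $\xi$ generically, so that $|Z(\xi)|\ge2$. Given $g\in G$, take an isotopy $\phi_p$, $p\in[0,1]$, from the identity to $g$, and perturb so that the loop $\xi_p=\phi_p^*\xi$ is generic. Consider the sweep-outs $\phi_p(S_t)$ of $(S^3,\xi)$.

Suppose $|Z(\xi_p)|\ge2$. Overtwisted discs close to distinct levels in $Z(\xi_p)$ are disjoint. So all overtwisted discs close to these levels lie in one component $x_p\in\mathcal V$. The condition $|Z(\xi_p)|\ge2$ is open, and $x_p$ is locally constant.

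Suppose $Z(\xi_p)=\{t\}$. Then $\phi_p(S_t)$ has tight complement. By (3) and Lemma 5.2 it is special, and $(s_1,s_2)$ are local coordinates at $(p,t)$.

By Giroux's crossing lemma [G2, Lemme 2.14], both $s_i$ pass from negative to positive as $t$ increases. For nearby $p'\ne p$, the levels of $\xi_{p'}$ thus pass from the negative quadrant to the positive one and avoid the origin. They must cross an open quadrant where the signs differ. So $Z(\xi_{p'})$ is infinite, and $x_{p'}$ is an endpoint of the edge of this special sphere.

The set of $p$ with $|Z(\xi_p)|=1$ is therefore closed and discrete, hence finite. So an edge path joins $x_0$ to $x_1=gx_0$. Since $G$ is transitive on $\mathcal V$, the graph is connected.

### The group

The graph is connected and infinite. It has no loops, since all edges are equivalent. A vertex stabiliser has order two and acts transitively on the edges at that vertex. So every vertex has valence at most two.

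An infinite, connected, vertex-transitive graph with this property is a line. Each vertex stabiliser acts on it by the reflection. Hence
$$G\cong\mathrm{Aut}(\text{line})=\mathbb Z/2*\mathbb Z/2.$$

### Knots

Let $T$ be a transverse knot violating the Bennequin inequality, and let $\Sigma$ be a Seifert surface of minimal genus. In a thin product neighbourhood $\mathring\Sigma\times(-1,1)$, every subset $\mathring\Sigma\times(a,b)$ is overtwisted by (T2). So the overtwisted discs in this neighbourhood lie in one component $x(T)\in\mathcal V$.

This component is locally constant in $(T,\Sigma)$, and it is the same for Seifert surfaces with disjoint interiors. Any two minimal genus Seifert surfaces are joined by a sequence of such surfaces in which consecutive ones are disjoint [ST]. So $x(T)$ is an invariant of transverse isotopy. It is $G$-equivariant, and hence the orbit of $T$ contains infinitely many isotopy classes.

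The unknot $O$ of §3.1 is non-loose, because Legendrian surgery on it gives the tight $S^1\times S^2$. The transverse push-offs of $O$ and of its reverse $\psi O$ both have $\mathrm{sl}=1$. They determine vertices $x$ and $\psi x$. These are distinct by Theorem 3.1 with $n=1$, since the disc $\Delta^+$ there was arbitrary. An element of $G$ preserving the oriented isotopy class of $O$ fixes two vertices of the line, so it is trivial.

By Eliashberg–Fraser [EF], contactomorphisms act transitively on oriented non-loose unknots with given $(\mathrm{tb},\mathrm{rot})=(t,\pm(t-1))$. Each such knot stabilises to a non-loose unknot with $\mathrm{tb}=1$ (see also the front diagrams in [Vo, §2.4]). Its stabiliser in $G$ is therefore trivial too. This completes the proof of Theorem C. ∎
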